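\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Constant Mean Curvature Hypersurfaces\\ of Prescribed Diffeomorphism Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq 3$. For an open and dense set of metrics on any closed $(n+1)$-manifold, every closed, connected, stably parallelizable $n$-manifold admits an immersion with constant mean curvature $H$, for every sufficiently large $H$. No handles are added and no symmetry is imposed. In particular, every closed orientable $3$-manifold is a constant mean curvature hypersurface of a generic Riemannian $4$-manifold. The same construction shows that every finitely presented group is the fundamental group of a closed immersed constant mean curvature hypersurface in the round sphere $\Sph^N$, for each $N\geq 37$. The hypersurfaces are obtained by gluing a tree of small spheres to a minimal neck which carries all of the topology.
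\end{abstract}

\section{Introduction}

\paragraph{The topology of constant mean curvature hypersurfaces.}
Which closed manifolds occur as constant mean curvature (CMC) hypersurfaces of a given Riemannian manifold? For surfaces in $\Sph^3$ and $\R^3$, every orientable topological type occurs, by the work of Lawson \cite{La}, Wente \cite{We} and Kapouleas \cite{K1,K2}. Much less is known in higher dimensions. Carlotto and Schulz \cite{CS} point out that there is no characterization of the topological types of minimal hypersurfaces in round spheres, even among immersions.

The examples in the literature come mainly from two sources. Symmetry reduction \cite{HL} and its isoparametric and min-max variants give special families, such as the sphere bundles of Firester and Tsiamis \cite{FT} and the Seifert manifolds of Wang \cite{Wa}. Gluing joins copies of a few known hypersurfaces by small necks \cite{BK,KZ}. Butscher \cite{B} glues hyperspheres in $\Sph^{n+1}$ along networks of geodesics, and shows that little or no symmetry is needed when a balancing map has a zero of full rank. The resulting manifolds are connected sums of copies of $\Sph^1\times\Sph^{n-1}$.

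In a general closed ambient manifold of dimension at most seven, min-max theory \cite{ZZ} gives CMC hypersurfaces but does not control their topology. For surfaces there are results with genus bounds; see Gaia and Li \cite{GL}. Perturbation methods give small spheres \cite{Y,PX}, tubes around minimal submanifolds \cite{MMP}, and chains of spheres \cite{BM}.

Gluing has two limitations as a way of prescribing topology. Spheres and catenoids supply only one-handles. Moreover, in a space form the flux through a separating neck vanishes \cite{KKS}, so a balanced network of spheres must contain cycles. The first limitation will be removed here by constructing necks of arbitrary topology. The second disappears when the ambient geometry exerts a force on small spheres.

\paragraph{Statement of results.}
A two-sided closed hypersurface immersed in $\R^{n+1}$ or $\Sph^{n+1}$ is stably parallelizable. Conversely, by Hirsch's theorem \cite{Hi}, every closed stably parallelizable $n$-manifold has a two-sided immersion in $\R^{n+1}$. For generic metrics, the CMC equation turns out to impose no further restriction.

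\begin{mainthm}\label{main1}
Let $X$ be a closed manifold of dimension $n+1\geq4$. There is an open and dense set of smooth metrics $g$ on $X$ with the following property. For every closed, connected, stably parallelizable $n$-manifold $M$ there is $H_0=H_0(g,M)$ such that, for each $H\geq H_0$, the manifold $M$ admits an immersion into $(X,g)$ with constant mean curvature $H$.
\end{mainthm}

For these metrics on $\Sph^{n+1}$, which include metrics arbitrarily close to the round one, the question above therefore has a complete answer: a closed connected $n$-manifold admits an immersion of non-zero constant mean curvature if and only if it is stably parallelizable. This class contains all closed orientable $3$-manifolds and all homotopy spheres \cite{KM}. For $n\geq4$ it realizes all finitely presented fundamental groups.

The method also has consequences for the round metric. Let $F_a$ be the manifold of complete flags in $\mathbb C^a$.

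\begin{mainthm}\label{main2}
Let $3\leq n\leq 9$ and $q\geq1$, and let $M$ be a closed, connected, stably parallelizable $n$-manifold. For every sufficiently large $H$, the manifold $M\times F_{n+2}\times\Sph^q$ admits an immersion with constant mean curvature $H$ into the round sphere of dimension $(n+2)^2-1+q$. Consequently, for each $N\geq37$, every finitely presented group is the fundamental group of a closed immersed CMC hypersurface of the round $\Sph^N$.
\end{mainthm}

Both results follow from one theorem. Call a critical point of a function on a Riemannian $(n+1)$-manifold \emph{non-resonant} if the eigenvalues $\beta_0,\dots,\beta_n$ of its Hessian are non-zero and
\begin{equation}\label{nonres}
\beta_c/\beta_a\notin\{j(2j-1):j\geq1\}=\{1,6,15,\dots\}\qquad\text{for } c\neq a.
\end{equation}

\begin{thm}\label{general}
Let $(X,g)$ be a Riemannian manifold of dimension $n+1\geq4$, let $\vartheta>0$ be a smooth function on $X$, and let $o\in X$. Suppose that either
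\begin{enumerate}
\item[(i)] $o$ is a non-resonant critical point of $\vartheta$; or
\item[(ii)] $\vartheta\equiv1$ and $o$ is a non-resonant critical point of the scalar curvature.
\end{enumerate}
Let $M$ be a closed, connected, stably parallelizable $n$-manifold. Then for every sufficiently large $\lambda$ there is an immersion of $M$ with mean curvature $\lambda\vartheta$, whose image lies within distance $O(1/\lambda)$ of $o$.
\end{thm}

The hypersurfaces constructed here are immersed, and no claim of embeddedness is made. The question of realizing $M$ itself in the round $\Sph^{n+1}$, without the extra factors of Main Theorem \ref{main2}, is not settled by this paper.

\paragraph{The method.}
First, many small half-catenoids are attached to an arbitrary immersion of $M$ in $\R^{n+1}$, so that their forces cancel its mean curvature. This gives a complete minimal hypersurface diffeomorphic to $M$ with finitely many points removed. Second, a few much smaller ends are added, after which the forces on the ends can be varied freely. This step uses $n\geq3$ in an essential way. Third, each end is closed off by a tree of spheres, whose branches are long chains hanging in the force field near $o$. Their lengths can be chosen to supply the required forces, and the trees do not change the topology.

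Several ingredients come from earlier work. The force on a small sphere was computed by Ye \cite{Y}, and Butscher and Mazzeo \cite{BM} used it to balance chains of spheres. Minimal surfaces with catenoidal ends serve as junctions in the work of Mazzeo and Pacard \cite{MP}. Fakhi and Pacard \cite{FP} attach half-catenoids to minimal hypersurfaces. Treating many small necks as point sources is the idea of linearized doubling \cite{KMc,ChS}. The Lagrangian structure of the moduli space is modelled on \cite{KMP,PR}.

\section{The Building Blocks}

Throughout, $n\geq3$. Hypersurfaces are immersed and carry a unit normal $\nu$. The mean curvature is $H=\operatorname{div}\nu$, and its linearization under normal deformations is $-L$, where $L$ is the Jacobi operator. Put
\[
\omega=|\Sph^{n-1}|,\qquad \Gamma(x)=-\frac{|x|^{2-n}}{n-2}\quad(x\in\R^n).
\]
H\"older norms have exponent $1/2$. The notation $\|f\|_d$ means $\sup|f|+d^{1/2}[f]_{1/2}$, with the seminorm taken over pairs of points at distance at most $d$.

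\subsection{The Spheres}

Let $r>0$ be small, and use normal coordinates at $o$ dilated by $1/r$. On bounded sets, the metric $g_r=r^{-2}g$ differs from the Euclidean metric by $O(r^2)$ in every $C^j$ norm. Set $h_r(x)=n\vartheta(\exp_o rx)/\vartheta(o)$. With $\lambda=n/(r\vartheta(o))$, the equation to be solved is
\[
\cH:=H-h_r=0 .
\]
Let $\tau=r^2$ in case (i) of Theorem \ref{general}, and $\tau=r^4$ in case (ii).

\begin{lemma}\label{spheres}
There is a matrix $B$, which is a non-zero multiple of the Hessian at $o$ of $\vartheta$ or of $\Scal$ respectively, with the following property. For $x$ in a bounded set and $r$ small, there are immersions $S_{x,r}(\Theta)=x+\Theta+O(r^2)$ of $\Sph^n$, smooth in $x$, such that
\[
\cH(S_{x,r})=O(\tau),\qquad \int_{\Sph^n}\cH(S_{x,r})\,\Theta=-\omega\tau\,(Bx+o(1)).
\]
The $O(\cdot)$ estimates hold in every $C^j$ norm.
\end{lemma}

\begin{proof}
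On the hypersurface $\Theta\mapsto\exp_p(r(1+w(\Theta))\Theta)$ in $(X,g)$, consider the quantity $rH-n\vartheta/\vartheta(o)$. It depends smoothly on $(p,r,w)$ near $(o,0,0)$, and its derivative in $w$ there is $-(\Delta+n)$. The implicit function theorem gives a unique small $w$, orthogonal to the first spherical harmonics, for which this quantity equals $\langle\mu(p,r),\Theta\rangle$ for some vector $\mu$. By uniqueness and the symmetry $(r,\Theta)\mapsto(-r,-\Theta)$, the vector $\mu$ is odd in $r$.

Expanding $\vartheta$ to first order gives $\mu=-nr\nabla\log\vartheta(p)+O(r^3)$. When $\vartheta\equiv1$, Ye's computation \cite{Y} (see also \cite{PX}) shows that the coefficient of $r^3$ is $c_n\nabla\Scal(p)$ with $c_n\neq0$. The remainder is then $O(r^5)$ by oddness. Now take $p=\exp_o(rx)$ and use that $o$ is a critical point.
\end{proof}

\subsection{The Necks}

\begin{defn}
A \emph{neck} is a connected, complete, two-sided minimal hypersurface $C$ immersed in $\R^{n+1}$ which, outside a compact set, consists of finitely many graphs
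\[
x\mapsto c_i+x+U_i(x)\,n_i,\qquad x\in n_i^\perp,\ |x|\geq R,\qquad U_i=t_i\Gamma+O(|x|^{-n}).
\]
Here $n_i$ is the limit of $\nu$, $t_i\neq0$, and the expansion may be differentiated. The vector $v_i=t_in_i$ is the \emph{force} of the end, and $(c_i,v_i)$ are its \emph{data}. The \emph{type} of $C$ is the closed manifold obtained by adding a point to each end, with $x/|x|^2$ as a chart.
\end{defn}

A catenoid is a neck of type $\Sph^n$. Dilation by $\eps$ multiplies forces by $\eps^{n-1}$. Since the coordinate functions are harmonic, the forces of a neck with $k$ ends lie in
\[
V=\{v\in(\R^{n+1})^k:\textstyle\sum v_i=0\}.
\]

Let $\rho\geq1$ be a smooth function on $C$ comparable to $|x|$ on the ends. Let $C^{j}_\delta$ be the weighted H\"older space of $C^{j,1/2}$ functions of size $O(\rho^\delta)$; the weight may differ from end to end. The following standard facts \cite{LM,Ba} will be used. If no weight is the degree of a homogeneous harmonic function on $\R^n\setminus\{0\}$, then $L:C^2_\delta\to C^0_{\delta-2}$ is Fredholm, and its range is the annihilator of the Jacobi fields in $C^2_{2-n-\delta}$. When the weight is lowered across such a degree, a solution acquires a term asymptotic to a harmonic function of that degree.

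Fix the dual weights
\[
\delta_+=\tfrac32,\qquad \delta_-=\tfrac12-n .
\]
The degrees between them are $1$, $0$, $2-n$ and $1-n$, and they correspond to variations of the data. Indeed, the normal variation of an end under a change $(\dot c,\dot v)$ of its data is, modulo $C^2_{\delta_-}$,
\begin{equation}\label{def}
-\langle\dot n,x\rangle+\langle\dot c,n\rangle+\dot t\,\Gamma-t\langle\dot c,\nabla\Gamma\rangle .
\end{equation}
Let $\cD$ be the space of functions which have the form \eqref{def} modulo $C^2_{\delta_-}$ on each end. Then $L\cD\subset C^0_{\delta_--2}$, and all Jacobi fields in $C^2_{\delta_+}$ belong to $\cD$. If $\varphi,\psi\in\cD$ have data $(\dot c,\dot v)$ and $(\dot c',\dot v')$, then Green's formula gives
\begin{equation}\label{green}
\int_C(\psi L\varphi-\varphi L\psi)=\omega\sum_i\big(\langle\dot v_i,\dot c_i'\rangle-\langle\dot v_i',\dot c_i\rangle\big).
\end{equation}

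Call $C$ \emph{non-degenerate} if it has no non-zero Jacobi field in $C^2_{\delta_-}$. In that case $L:C^2_{\delta_+}\to C^0_{\delta_+-2}$ has a bounded right inverse.

\begin{prop}\label{moduli}
If $C$ is non-degenerate, then $L:\cD\to C^0_{\delta_--2}$ is onto. The necks near $C$ form a smooth manifold $Y$ of dimension $k(n+1)$, consisting of non-degenerate necks of the same type. Its tangent space is the space of Jacobi fields in $\cD$. The data identify this space with a Lagrangian subspace for the form on the right of \eqref{green}.
\end{prop}

Here necks are taken up to reparametrization. Two necks are near if their compact parts and their data are near, and their remainders $U_i-t_i\Gamma$ are near in $C^2_{\delta_-}$.

\begin{proof}
Deform $C$ by changing the data of its ends while keeping the remainders, interpolating on a compact set, and then adding a graph in $C^2_{\delta_-}$. This parametrizes the hypersurfaces near $C$ by a neighbourhood of zero in $\cD$. The mean curvature is a smooth map into $C^0_{\delta_--2}$ with derivative $-L$, and its zeros are the necks near $C$.

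A Jacobi field in $C^2_{\delta_+}$ which annihilates $L\cD$ has zero data by \eqref{green}, and hence vanishes. Thus $L$ is onto, and the implicit function theorem gives $Y$. Non-degeneracy persists because injective Fredholm operators form an open set.

The Jacobi fields in $\cD$ are determined by their data, and these form an isotropic subspace by \eqref{green}. Suppose the data of $\varphi\in\cD$ are orthogonal to this subspace for the form in \eqref{green}. Then $L\varphi=Lw$ for some $w\in C^2_{\delta_-}$, so $\varphi-w$ is a Jacobi field with the same data as $\varphi$. The subspace is therefore Lagrangian.
\end{proof}

\begin{defn}
A non-degenerate neck is \emph{regular} if the force map $Y\to V$ is a submersion at $C$.
\end{defn}

A regular neck belongs to a smooth family $C(v)$ having every nearby system of forces $v\in V$.

On a catenoid, $L$ is an isomorphism for the weight $\delta_+$ on one end and $\delta_-$ on the other. To see this, separate variables. The Jacobi fields in the spherical modes $0$ and $1$ come from rigid motions and dilations. None of them has zero data on an end, because one end determines the catenoid. A Jacobi field in a mode $j\geq2$ with growth at most $\rho^{3/2}$ decays like $\rho^{2-n-j}$ at both ends. It vanishes by the maximum principle, applied to its quotient by the positive radial factor of the mode $1$ fields which come from translations. So $L$ is injective for the mixed weight. The dual weight is obtained by exchanging the ends, so $L$ is also onto. In particular catenoids are non-degenerate, and rotations and dilations show that they are regular.

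\section{The Exact Solution up to a Localized Error}

\subsection{Gluing a Neck to Given Sheets}

All the gluing in this paper is done by the following proposition. It produces no error inside the neck. Instead, it returns an error on each adjoining sheet, whose integral is the force.

Let $C$ range over a compact smooth family of non-degenerate necks. Let $\eps$ be small, and define $d$ by
\[
d^n=\eps^{n-1}.
\]
On the unit ball of $\R^{n+1}$, take a metric which is Euclidean at the origin and a function $h$, both with $C^4$ norm at most $K$. Write $\cH=H-h$. There are two cases.
\begin{enumerate}
\item[(A)] All the ends of $C$ are \emph{attached}.
\item[(B)] The metric is Euclidean on $\R^{n+1}$, $h=0$, and $C$ is a catenoid with one attached end and one \emph{free} end.
\end{enumerate}
For each attached end, a \emph{sheet} $N_i$ is given. This is the graph of a function $f_i$ over the disk $|x|\leq2d$ in the plane $\eps c_i+n_i^\perp$, with
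\[
f_i(0)=0,\qquad\nabla f_i(0)=0,\qquad\|\nabla^2f_i\|_d\leq K .
\]

\begin{prop}\label{local}
For $\eps$ small in terms of $K$, one can replace the disks $|x|<d$ in the sheets by a perturbation of a truncation of $\eps C$, obtaining a $C^{2,1/2}$ hypersurface $N'$. There are functions $e_i$ on $N_i$, supported in $d/2\leq|x|\leq d$, with the following properties.
\begin{enumerate}
\item[(a)] If $\cH(N_i)+e_i=0$ on $|x|\leq d$ for each $i$, then $\cH=0$ on the replaced part of $N'$. In case (B), the free end has the same data as the free end of $\eps C$.
\item[(b)] One has $\|e_i\|_d\leq C_0$ and $\int e_i=\omega d^n(t_i+o(1))$. The constant $C_0$ does not depend on $K$, and $o(1)\to0$ uniformly as $\eps\to0$ with $K$ fixed.
\item[(c)] For fixed $\eps$, the $e_i$ depend continuously in $C^0$ on the neck, the metric, $h$ and the sheets, the last being given the $C^2$ topology.
\item[(d)] In case (B), suppose that $N'$ is minimal. If $\varphi$ is a Jacobi field on $N'$ lying in $C^2_{\delta_-}$ on the free end, then on the attached end
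\[
|\varphi|\leq C\,(|x|/d)^{3/2}\sup_{d/2\leq|x|\leq d}|\varphi| .
\]
If the supremum is zero, then $\varphi=0$.
\end{enumerate}
\end{prop}

Topologically, $N'$ is the connected sum of the sheets with the type of $C$, with one point removed in case (B).

\begin{proof}
Dilate by $1/\eps$, and put $D=d/\eps=\eps^{-1/n}$. The neck is now $C$. The sheets are graphs over $|x|\leq2D$ of functions $\hat f_i$ with $\nabla^2\hat f_i=O(\eps)$. The metric is Euclidean up to $O(\eps\rho)$, and the prescribed curvature is $O(\eps)$. Constants in this proof may depend on $K$, except for $C_0$.

Choose a cut-off $\eta_i$ on each attached end, with $\eta_i=0$ for $|x|\leq2R$ and $\eta_i=1$ for $|x|\geq3R$. Choose a vector field $Z$ along $C$ with $\langle Z,\nu\rangle=1$ which is parallel to $n_i$ on each end. On the part of $C$ where $|x|\leq 2D$ on the attached ends, set
\[
X_w=C+\sum_i\eta_i\hat f_in_i+wZ,\qquad F(w)=\cH(X_w)-\sum_i\eta_i\,\cH(N_i).
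\]
On a fixed compact set, $F(0)=O(\eps)$. Where $\eta_i=1$, one has $F(0)=\cH(\hat f_i+U_i)-\cH(\hat f_i)$. Since $U_i$ solves the Euclidean minimal surface equation, this is
\[
O\big(\eps\rho|\nabla^2U_i|+\eps|\nabla U_i|+\eps^2|U_i|\big)=O(\eps\rho^{1-n}).
\]
The scale-invariant H\"older seminorms satisfy the same bounds. On the free end, $F(0)=0$.

Use the weight $\delta_+$ on the attached ends and $\delta_-$ on the free end. In both cases $L$ has a bounded right inverse $G$, which can be chosen to depend continuously on $C$. Let $\chi_1$ be a cut-off at scale $D$ which equals $1$ except where $|x|>D$ on an attached end, and vanishes there near $|x|=2D$. Then $\|\chi_1F(0)\|=O(\eps)$. On the support of $\chi_1$, the derivative of $F$ at $w$ differs from $-L$ by an operator of norm $O(\eps D+\|w\|D^{1/2})$. Hence
\[
w\mapsto G\big(\chi_1(F(w)+Lw)\big)
\]
is a contraction on a ball of radius $O(\eps)$. Its fixed point satisfies $F(w)=0$ wherever $\chi_1=1$.

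Let $\chi$ be a cut-off at scale $D$ on the attached ends, equal to $1$ for $|x|\leq0.6D$ and to $0$ for $|x|\geq0.9D$. Define $N'$ to be $X_w$ away from the regions $|x|\geq D/2$ of the attached ends. In these regions, let it be the graph of $\hat f_i+\chi\,(U_i+w|Z|)$. Put $\hat e_i=\cH(N')-\cH(N_i)$ for $|x|\geq D/2$, and $\hat e_i=0$ for $|x|<D/2$. Note that $\hat e_i$ vanishes for $|x|\leq 0.6D$. Undoing the dilation gives $e_i=\hat e_i/\eps$.

If $\cH(N_i)+e_i=0$, then $\cH(N_i)=0$ for $|x|\leq D/2$ in the dilated picture, and (a) follows from $F(w)=0$. The data of the free end are unchanged because $w\in C^2_{\delta_-}$ there.

On the annulus $D/2\leq|x|\leq D$, one has $\nabla^2w=O(\eps D^{-1/2})$ and $D^{-n}=\eps$. Therefore
\[
\hat e_i=-t_i\,\Delta(\chi\Gamma)+o(\eps)
\]
in the H\"older norm at scale $D$. The integral of $-\Delta(\chi\Gamma)$ over the annulus is $\omega$, which proves (b). Statement (c) follows from the uniqueness of the fixed point and the Arzel\`a--Ascoli theorem.

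For (d), the Jacobi operator of $N'$ differs from $L$ by an operator of norm $o(1)$ in the weighted spaces. Apply the isomorphism property of $L$ to $\chi\varphi$, and use interior estimates on the annulus. This gives $\|\chi\varphi\|\leq CD^{-3/2}\sup_{D/2\leq|x|\leq D}|\varphi|$, as required. If the supremum vanishes, then $\varphi=0$ by unique continuation.
\end{proof}

\subsection{Function Spaces on the Sheets}\label{spaces}

Let $\Sigma$ be a smooth compact hypersurface with finitely many marked points. Let $\varrho$ be $d$ plus the distance to the marked points. Write $|u|_{j,x}$ for the $C^{j,1/2}$ norm of $u$ near $x$ at scale $\varrho(x)$, and set
\[
\|u\|_{*}=\sup_x\varrho^{n-2}|u|_{2,x},\qquad \|f\|_{**}=\|f\|_{L^1}+\sup_x\varrho^n|f|_{0,x}.
\]
A Green's operator for $L$, defined modulo the kernel, is bounded from $\|\cdot\|_{**}$ to $\|\cdot\|_*$ uniformly in $d$. Indeed, its kernel is $O(\dist^{2-n})$. One uses the pointwise bound on $f$ within distance $\varrho(x)/2$ of $x$, the $L^1$ bound elsewhere, and then Schauder estimates.

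Suppose that $\|u\|_*\leq K_1d^n$, and that $d$ is small in terms of $K_1$. The non-linear part $Q(u)$ of the mean curvature of the normal graph of $u$ is $O(\|u\|_*^2\varrho^{1-2n})$. Hence
\begin{equation}\label{quad}
\|Q(u)\|_{**}=o(d^n).
\end{equation}
At each marked point the graph is a sheet for Proposition \ref{local}, with $K$ depending on $K_1$. The resulting errors satisfy $\|e_i\|_{**}\leq Cd^n$, with $C$ independent of $K_1$.

The equations on the sheets and the balancing equations will be solved together by the following lemma.

\begin{lemma}\label{fixed}
Let $E_0$ be a $C^1$ map into $\R^m$ with a non-degenerate zero $\xi_0\in\R^m$. There are a closed ball $\mathcal U$ about $\xi_0$ and a number $c>0$ with the following property. Suppose $\mathcal K$ is a compact convex subset of a Banach space, and $G:\mathcal K\times\mathcal U\to\mathcal K$ and $E:\mathcal K\times\mathcal U\to\R^m$ are continuous with $|E(u,\xi)-E_0(\xi)|\leq c$. Then there is $(u,\xi)$ with $G(u,\xi)=u$ and $E(u,\xi)=0$.
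\end{lemma}

\begin{proof}
If $\mathcal U$ is small, $\xi\mapsto\xi-\mathrm DE_0(\xi_0)^{-1}E_0(\xi)$ maps it into the ball of half the radius. For small $c$, apply Schauder's fixed point theorem to $(G,\ \xi-\mathrm DE_0(\xi_0)^{-1}E)$.
\end{proof}

In every use of Schauder's theorem below, the function variable ranges over a closed ball in a H\"older norm. This ball is given the topology of a slightly smaller H\"older exponent and, on non-compact ends, a slightly weaker weight. It is then compact, and continuity of the maps follows from Proposition \ref{local}(c) and interpolation.

\section{Necks of Prescribed Type}

\subsection{A Non-Degenerate Neck}

\begin{prop}\label{exist}
Every closed, connected, stably parallelizable $n$-manifold $M$ is the type of a non-degenerate neck.
\end{prop}

\begin{proof}
Fix a two-sided immersion of $M$ in $\R^{n+1}$, with mean curvature $H_M$. For small $d$, choose a maximal $10d$-separated subset of $M$ and let $Q_j$ be its Voronoi cells. Each cell contains the ball of radius $5d$ about its centre and lies in the ball of radius $10d$. In each cell choose two points $p_j^\pm$, at distance $2d$ from the centre in opposite directions.

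\paragraph{Step 1. A linear estimate.}
Suppose $\|f\|_d\leq1$ and $\int_{Q_j}f=0$ for all $j$. Then the solution of $\Delta u=f$ with mean zero satisfies
\begin{equation}\label{cell}
\|u\|_{C^1}\leq Cd\log(1/d),\qquad\|\nabla^2u\|_d\leq C .
\end{equation}
To prove this near a point $x$, write $u$ as the sum of the potentials of the cells. The cells within distance $100d$ of $x$ together contribute $O(d^2)$, and their derivatives are controlled by Schauder estimates at scale $d$. A more distant cell has zero total mass. If it lies at distance $\ell$, it therefore contributes $O(d^{n+1}\ell^{1-n-l})$ to $\nabla^lu$. Summing over cells gives $O(d)$, $O(d\log(1/d))$, $O(1)$ and $O(1/d)$ for $l=0,1,2,3$. This proves \eqref{cell}.

\paragraph{Step 2. Existence.}
Fix $\Lambda>0$, independent of $d$, such that $|\int_{Q_j}H_M|\leq\omega\Lambda d^n/4$ for all $j$. The unknowns are a function $u$ and numbers $t_j^+$ satisfying
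\[
\|u\|_{C^1}\leq d^{1/2},\qquad\|\nabla^2u\|_d\leq K_1,\qquad t_j^+\in[\Lambda/2,3\Lambda/2].
\]
Put $t_j^-=\Lambda$, and let $M_u$ be the normal graph of $u$. At the point of $M_u$ over $p_j^\pm$, apply Proposition \ref{local}(B). Use a catenoid whose forces have length $t_j^\pm$ and which lies on the side $\pm\nu$ of the tangent plane. The errors $e_j^\pm$ have disjoint supports contained in $Q_j$, and
\[
\int e_j^\pm=\mp\omega d^nt_j^\pm+o(d^n).
\]

The equation $H(M_u)+\sum e_j^\pm=0$ can be written as $\Delta u=f$, where
\[
f=H(M_u)+\Delta u+\sum e_j^\pm=H_M+\sum e_j^\pm+o(1)
\]
in the norm $\|\cdot\|_d$. Thus $\|f\|_d\leq C_1$ for small $d$, with $C_1$ independent of $K_1$. The masses of the cells are
\[
m_j:=\int_{Q_j}f=\int_{Q_j}H_M-\omega d^n(t_j^+-\Lambda)+o(d^n).
\]
Let $b_j$ be a bump function in $Q_j$ with integral one and $\|b_j\|_d\leq Cd^{-n}$. Consider the map
\[
u\mapsto\Delta^{-1}\Big(f-\sum m_jb_j\Big),\qquad t_j^+\mapsto t_j^++\frac{m_j}{\omega d^n}.
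\]
By \eqref{cell}, it preserves the set of unknowns if $K_1$ is chosen large and then $d$ small. At a fixed point, all $m_j$ vanish and $\Delta u=f$. By Proposition \ref{local}(a) the glued hypersurface is minimal, and hence smooth. It is a neck of type $M$.

\paragraph{Step 3. Non-degeneracy.}
Suppose that these necks carry non-zero Jacobi fields in $C^2_{\delta_-}$ for a sequence $d\to0$. Normalize them so that their maximum modulus is one on the part lying over $M$ outside the disks $|x|<d/2$. This is possible by Proposition \ref{local}(d). Dilate by $1/d$ about a point where the maximum is attained.

A subsequence converges to a non-zero harmonic function on $\R^n$ minus a non-empty discrete set. By Proposition \ref{local}(d), the limit is bounded and tends to zero at the punctures. It therefore extends to a bounded harmonic function on $\R^n$ with a zero. This contradicts Liouville's theorem.
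\end{proof}

\subsection{A Regular Neck}

The trees of spheres used later can supply the forces of a neck only approximately. It is therefore necessary that these forces can be varied freely.

Start with the neck of Proposition \ref{exist}. After a small move in $Y$, assume that the force map has constant rank near $C$. Its image is then locally a submanifold of $V$. Let $T$ be the tangent space to this submanifold at the force system $v$ of $C$, and let $W$ be the orthogonal complement of $T$ in $V$. If $W=0$, then $C$ is regular. Suppose $W\neq0$.

Consider the necks near $C$ which have the same forces $v$, translated so that $\sum c_i=0$. By the Lagrangian property, at each of them the possible variations $\dot c$ within this family fill out exactly $W$. These necks thus form a family $C_s$, with $s\in W$ small, whose centres are $c(s)=c(0)+s$. For $\xi\in W$, let $\psi_{\xi,s}$ be the Jacobi field on $C_s$ with data $(\xi,0)$.

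The next lemma shows that this family can be pinned by adding small forces.

\begin{lemma}\label{pin}
There are finitely many distinct points $p_j^0\in C_0$ at which the second fundamental form is invertible, and non-zero normal vectors $w_j^0$ at these points with $\sum w_j^0=0$, such that
\[
f(s)=\sum_j\langle w_j^0,p_j(s)\rangle
\]
has a non-degenerate critical point at $s=0$. Here $p_j(s)$ is the point of $C_s$ near $p_j^0$ whose normal is parallel to $w_j^0$.
\end{lemma}

\begin{proof}
Since $\sum w_j^0$ will be zero, each $C_s$ may be translated so that its first end is centred at the origin. This end is then the graph of a function $u_s=t\Gamma+O(|x|^{-n})$ over a fixed hyperplane, with $t$ fixed. Write $u=u_0$. Let $\mathcal L$ be the linearization at $u$ of $u\mapsto\operatorname{div}(\nabla u/\sqrt{1+|\nabla u|^2})$. It is self-adjoint and asymptotic to $\Delta$.

The derivatives of $u_s$ at $s=0$ solve $\mathcal L\varphi=0$ and are $O(|x|^{-n})$. The derivative in a non-zero direction of $W$ does not vanish identically, since the corresponding Jacobi field is not a translation. Nor can it decay faster than every power of $|x|$. Indeed, after a Kelvin transform the equation has Lipschitz leading coefficients and bounded lower-order coefficients, so strong unique continuation \cite{AKS} applies. Each such derivative therefore has a homogeneous harmonic leading term. One can thus choose linear coordinates $s_a$ on $W$ such that
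\[
\varphi_a:=\partial_au_s|_{s=0}=|x|^{-m_a}\big(Y_a(x/|x|)+o(1)\big),\qquad m_a=n-2+j_a .
\]
Here the $Y_a$ are orthonormal spherical harmonics of degrees $j_a\geq2$, and the expansion may be differentiated.

For large $|x|$, the Hessian
\[
\nabla^2u=t|x|^{-n}\Big(I-n\frac{x\otimes x}{|x|^2}+o(1)\Big)
\]
is invertible. Put $w(x)=(-\nabla u(x),1)$. Let $h_x(s)$ be the critical value, near $x$, of the function $x'\mapsto u_s(x')-\langle\nabla u(x),x'\rangle$. This is the value of $\langle w(x),\cdot\rangle$ at the nearby point of $C_s$ with normal parallel to $w(x)$. At $s=0$,
\[
\partial_ah_x=\varphi_a(x),\qquad\partial_a\partial_bh_x=\partial_a\partial_bu_s(x)-Q_{ab}(x),
\]
where $Q_{ab}=\langle(\nabla^2u)^{-1}\nabla\varphi_a,\nabla\varphi_b\rangle$.

Fix a non-zero radial function $\zeta\geq0$, smooth and supported in an annulus. Let $\zeta_\ell(x)=\zeta(x/\ell)$, and consider the signed measure $\mu=(\mathcal L\zeta_\ell)\,dx$. It annihilates all solutions of $\mathcal L\varphi=0$. In particular, $\int w\,d\mu=0$ and $\int\partial_ah_x\,d\mu=0$.

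Differentiating the minimal surface equation twice shows that $\mathcal L(\partial_a\partial_bu_s)$ is the divergence of a field of size $O(|\nabla u||\nabla\varphi_a||\nabla\varphi_b|)$. Hence
\[
\int\partial_a\partial_bu_s\,d\mu=O(\ell^{-2-m_a-m_b}).
\]
On the other hand,
\[
Q_{ab}=t^{-1}|x|^{n-2-m_a-m_b}\Big(\langle\nabla Y_a,\nabla Y_b\rangle-\frac{m_am_b}{n-1}Y_aY_b+o(1)\Big).
\]
The integral over $\Sph^{n-1}$ of the leading term in the bracket is zero for $a\neq b$. For $a=b$ it is
\begin{equation}\label{key}
j_am_a-\frac{m_a^2}{n-1}=\frac{m_a(n-2)(j_a-1)}{n-1}>0 .
\end{equation}
Also $\int|x|^{2-n-2j}\Delta\zeta=2j(n-2+2j)\int|x|^{-n-2j}\zeta>0$. It follows that, as $\ell\to\infty$, the matrix
\[
\ell^{\,m_a+m_b+4-2n}\int\partial_a\partial_bh_x\,d\mu
\]
converges to an invertible diagonal matrix. Fix $\ell$ so large that the matrix is invertible.

The integral against $\mu$ of $x\mapsto(w(x),\partial_ah_x,\partial_a\partial_bh_x)$ lies in the linear span of the values of this map. So $\mu$ can be replaced by a finite sum of point masses, with non-zero weights $\mu_j$ at distinct points $x_j$, having the same integrals. Take $p_j^0$ to be the point over $x_j$, and $w_j^0=\mu_jw(x_j)$.
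\end{proof}

The quantity \eqref{key} vanishes when $n=2$. This reflects the linear structure of the space of minimal surfaces with a given Gauss map \cite{MR}.

\begin{prop}\label{regular}
Every closed, connected, stably parallelizable $n$-manifold $M$ is the type of a regular neck.
\end{prop}

\begin{proof}
Keep the notation above, with $W\neq0$. Let $\sigma_j$ be the sign of $\langle w_j^0,\nu\rangle$. Let $(a,w)$ range over a small closed ball about $(0,w^0)$ in the space defined by $\sum a_i+\sum w_j=0$. The aim is to construct, for small $d$, a neck of type $M$ with forces
\begin{equation}\label{target}
v_i+d^na_i\quad\text{on the old ends},\qquad d^nw_j\quad\text{on the new ends}.
\end{equation}

\paragraph{Step 1. Existence.}
The finite-dimensional unknowns are $s$ and points $p_j\in C_s$ near $p_j^0$. Parametrize $C_s$ by $C_0$, smoothly in these unknowns, so that $p_j$ corresponds to $p_j^0$. The remaining unknown is $\varphi\in\cD$ with $\|\varphi\|\leq K_1d^n$. The norm is that of Section \ref{spaces} near the marked points, and that of $\cD$ elsewhere.

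Deform $C_s$ by $\varphi$ as in Proposition \ref{moduli}, using a normal graph near the marked points. Apply Proposition \ref{local}(B) at $p_j$, with a catenoid on the side $\sigma_j\nu$ whose forces have length $|w_j|$. The equation to be solved is
\[
L\varphi=Q(\varphi)+\sum e_j .
\]
By Proposition \ref{moduli} and a local Green's operator at the marked points, $L$ has a uniformly bounded right inverse in these norms. Let $\varphi'$ be obtained by applying it to the right hand side. Add a Jacobi field to $\varphi'$, so that the component in $T$ of its force variation $\dot v$ equals that of $d^na$. By \eqref{quad}, $\|\varphi'\|\leq C_1d^n$ for small $d$, with $C_1$ independent of $K_1$. Take $K_1=C_1$.

Formula \eqref{green} and Proposition \ref{local}(b) give
\[
\langle\dot v,\xi\rangle=-d^n\sum_j\sigma_j|w_j|\,\psi_{\xi,s}(p_j)+o(d^n)\qquad(\xi\in W).
\]
Impose two further conditions: the deformed sheet has normal $\sigma_jw_j/|w_j|$ at $p_j$, and $a-d^{-n}\dot v$ is orthogonal to $W$. As $d\to0$, these equations converge uniformly to
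\[
\nu_s(p_j)=\sigma_j\frac{w_j}{|w_j|},\qquad\langle a,\xi\rangle+\sum_j\sigma_j|w_j|\,\psi_{\xi,s}(p_j)=0\quad(\xi\in W).
\]
For $(a,w)=(0,w^0)$, the first equations have the non-degenerate solution $p_j=p_j(s)$. The remaining ones then read $\mathrm df(s)=0$. By Lemma \ref{pin}, the system has a non-degenerate zero.

Lemma \ref{fixed} now gives a solution for all small $d$ and all $(a,w)$ in a ball independent of $d$. The result is a neck of type $M$, whose new ends have forces $d^nw_j$. The vector $\dot v-d^na$ is orthogonal to $T\oplus W=V$. It also lies in $V$, since the total force of the neck is zero. So it vanishes, and \eqref{target} holds.

\paragraph{Step 2. Non-degeneracy.}
All the necks obtained in this way are non-degenerate when $d$ is small. Otherwise, take non-zero Jacobi fields in $C^2_{\delta_-}$ along a sequence $d\to0$. Outside the disks $|x|<d/2$, normalize them in the supremum norm with weight $\varrho^{1/2}$ near the marked points and $\rho^{\delta_-}$ on the old ends. Far out on the old ends, the weighted norm is controlled by the values on a fixed annulus, since $\Delta$ is injective with closed range for the weight $\delta_-$. So the normalized size is bounded below at a sequence of points in a fixed compact set.

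If these points stay away from the marked points, the limit is a non-zero Jacobi field in $C^2_{\delta_-}$ on some $C_s$, with removable singularities. This is impossible. Otherwise, dilate by the reciprocal of the distance to the nearest marked point. By Proposition \ref{local}(d), the limit is a non-zero harmonic function on $\R^n\setminus\{0\}$ bounded by $C|x|^{1/2}$. This is also impossible.

\paragraph{Step 3. Regularity.}
Fix a small $d$. The set of all solutions in Step 1, as $(a,w)$ varies, is compact. The corresponding necks form a compact set in the topology of Proposition \ref{moduli}. Indeed, elliptic regularity gives smooth convergence on compact sets, and the uniform bounds in $C^2_{\delta_-}$ on the remainders improve to uniform bounds of order $|x|^{-n}$. By Step 2, this set is covered by finitely many of the manifolds $Y$. By \eqref{target}, the images of their force maps cover an open subset of the space of balanced forces. Sard's theorem gives a regular neck.
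\end{proof}

\section{Solution of the Finite-Dimensional Problem}

\subsection{The Balancing Map}

A \emph{configuration} is a finite tree with two kinds of vertices: spheres, indexed by $\alpha$, and regular necks, indexed by $\gamma$. Each edge $i$ joins a neck $\gamma(i)$ to a sphere $\alpha(i)$, and the edges at a neck correspond to its ends.

The parameters are the centres $x_\alpha\in\R^{n+1}$ of the spheres, the positions $y_\gamma\in\R^{n+1}$ of the necks, and the forces $v_i$. The forces sum to zero at each neck. Each $v_i$ determines the normal $n_i=\pm v_i/|v_i|$, the sign being fixed by the neck.

\begin{defn}
The \emph{balancing map} of the configuration has the components
\begin{equation}\label{bal}
x_{\alpha(i)}+n_i-y_{\gamma(i)}\quad\text{for each edge},\qquad\sum_{\alpha(i)=\alpha}v_i-Bx_\alpha\quad\text{for each sphere}.
\end{equation}
A zero is \emph{admissible} if it is non-degenerate and the normals $n_i$ at each sphere are distinct.
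\end{defn}

A neck with $k$ ends contributes $k(n+1)$ parameters, so there are as many equations as parameters.

\begin{prop}\label{glue}
If the balancing map has an admissible zero, then for all small $r$ the equation $\cH=0$ has a closed immersed solution in a fixed ball of $(\R^{n+1},g_r)$. It is diffeomorphic to a connected sum of the types of the necks.
\end{prop}

\begin{proof}
Define $d$ and $\eps$ by $d^n=\eps^{n-1}=\tau$. Add to the parameters a point $p_i\in\Sph^n$ near $n_i$ for each edge. Parametrize each sphere $S_{x_\alpha,r}$ of Lemma \ref{spheres}, smoothly in the parameters, so that the $p_i$ correspond to fixed marked points. Let $N_\alpha$ be the normal graph over it of a function $u_\alpha$ with $\|u_\alpha\|_*\leq K_1\tau$. Let $q_i\in N_\alpha$ be the point over $p_i$.

At $y_\gamma$, take affine coordinates which are orthonormal for $g_r(y_\gamma)$ and depend smoothly on $y_\gamma$. Place the neck $\eps C_\gamma(v)$ in these coordinates. For each of its ends, move the part of $N_{\alpha(i)}$ near $q_i$ rigidly, so that $q_i$ goes to $\eps c_i$ and the normal goes to $n_i$. Use a translation and the smallest rotation which achieves this. Apply Proposition \ref{local}(A) to the moved sheets, and carry the errors $e_i$ back to $N_{\alpha(i)}$.

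The equation $\cH(N_\alpha)+\sum e_i=0$ takes the form
\[
(\Delta+n)u_\alpha=f_\alpha,\qquad f_\alpha=\cH(S_{x_\alpha,r})+\sum_{\alpha(i)=\alpha}e_i+\mathcal R_\alpha .
\]
The term $\mathcal R_\alpha$ consists of $Q(u_\alpha)$ and a linear operator with coefficients $O(r^2)$ applied to $u_\alpha$. The latter has $\|\cdot\|_{**}$ norm $O(r^2\tau\log(1/d))$. Together with \eqref{quad}, this gives $\|\mathcal R_\alpha\|_{**}=o(\tau)$. Hence $\|f_\alpha\|_{**}\leq C_1\tau$ for small $r$, with $C_1$ independent of $K_1$.

Let $G$ send $u_\alpha$ to the image under $(\Delta+n)^{-1}$ of the part of $f_\alpha$ orthogonal to the first spherical harmonics. For $K_1$ large and $r$ small, $G$ preserves the balls $\|u_\alpha\|_*\leq K_1\tau$.

Now impose the finite-dimensional equations that each of the rigid motions above is the identity, and that $(\omega\tau)^{-1}\int f_\alpha\Theta=0$. Note that $|u_\alpha|+|\nabla u_\alpha|=O(d)$. By Lemma \ref{spheres} and Proposition \ref{local}(b), these equations converge uniformly as $r\to0$ to
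\[
x_{\alpha(i)}+p_i=y_{\gamma(i)},\qquad p_i=n_i,\qquad\sum_{\alpha(i)=\alpha}t_ip_i=Bx_\alpha .
\]
Eliminating the $p_i$ gives \eqref{bal}, so this system has a non-degenerate zero.

Lemma \ref{fixed} gives a solution of all the equations. At this solution the sheets have not been moved, and $\cH(N_\alpha)+\sum e_i=0$ on every sphere. By Proposition \ref{local}(a), the glued hypersurface satisfies $\cH=0$, and it is smooth by elliptic regularity. It is a connected sum of spheres and of the types of the necks, taken along a tree.
\end{proof}

\subsection{A Hanging Chain}

Let $b_0,\dots,b_n$ be an orthonormal basis of eigenvectors of $B$. From now on $\beta_0,\dots,\beta_n$ denote the eigenvalues of $B$; they are non-zero and satisfy \eqref{nonres}. Fix $b=\pm b_a$, put $\beta=\beta_a$, and let $\sigma$ be the sign of $\beta$.

Consider spheres with centres $z_1,\dots,z_m$, joined consecutively by catenoids. The sphere at $z_1$ is a leaf of the tree. The sphere at $z_m$ is joined by a further catenoid to a sphere with centre $z_{m+1}=x$. Let $S_j$ be the force of the end of the $j$th catenoid which is attached to $z_j$. Choose the unit normal of that catenoid so that this end has normal $-\sigma S_j/|S_j|$. The equations \eqref{bal} for the chain become
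\begin{equation}\label{chain}
S_j=\sum_{l\leq j}Bz_l,\qquad z_{j+1}=z_j-2\sigma\frac{S_j}{|S_j|}\qquad(1\leq j\leq m).
\end{equation}
For $x=0$ there is the straight solution $z_j=2(m+1-j)b$, with $S_m=\beta m(m+1)b$.

\begin{lemma}\label{hang}
For $x$ in a bounded set and $m$ large, the system \eqref{chain} has a non-degenerate solution, smooth in $x$, in which all $S_j/|S_j|$ are close to $\sigma b$. It satisfies
\[
S_m(x)=\beta m(m+1)b+mD^ax+o(m)
\]
in $C^1$ on this set. The matrix $D^a$ is diagonal in the basis $(b_c)$, does not depend on the sign of $b$, and satisfies $D^ab_a=\beta_ab_a$.
\end{lemma}

\begin{proof}
Put $\zeta_j=z_j/m$, and regard \eqref{chain} as an initial value problem starting from $\zeta_1$ near $2b$. It is the Euler scheme with step $1/m$ for
\[
\zeta'(s)=-2\sigma\frac{A(s)}{|A(s)|},\qquad A(s)=\frac1s\int_0^sB\zeta,\qquad0\leq s\leq1 .
\]
The straight solution is $\zeta=2(1-s)b$, for which $A=\beta(2-s)b$ stays away from zero. Averaging is bounded in the supremum norm. Gronwall's inequality, applied to the scheme and to its derivatives in the initial value, therefore shows that $\zeta_1\mapsto(\zeta_{m+1},S_m/m^2)$ converges in $C^2$ near $2b$ to $\zeta(0)\mapsto(\zeta(1),A(1))$.

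The linearization at the straight solution is diagonal. The component along $b$ is constant in $s$, and changes $A(1)$ by $\beta$ times this constant. The component $\phi$ along $b_c$, for $c\neq a$, satisfies
\[
\beta_as(2-s)\phi'=-2\beta_c\int_0^s\phi .
\]
In the variable $u=1-s$, it is a solution of Legendre's equation
\[
\big((1-u^2)\phi_u\big)_u+2(\beta_c/\beta_a)\phi=0
\]
which is bounded at $u=1$. Suppose such a solution is non-zero and vanishes at $u=0$. Its odd extension is then bounded on $[-1,1]$, so $2\beta_c/\beta_a=l(l+1)$ with $l$ odd. This is excluded by \eqref{nonres}.

Thus $\zeta(0)\mapsto\zeta(1)$ is a local diffeomorphism. The same is true of the discrete maps, uniformly for large $m$. Inverting them gives $S_m=m^2\Phi_m(x/m)$, where $\Phi_m$ converges in $C^1$ near $0$. The lemma follows, with $D^a=\lim\mathrm D\Phi_m(0)$.
\end{proof}

\subsection{Conclusion of the Proof of Theorem \ref{general}}

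Let $C$ be a regular neck of type $M$, given by Proposition \ref{regular}, with forces $v_i^0$ and normals $n_i^0$. Rotate it so that no $n_i^0$ is parallel to any $b_a$. Attach a sphere to each end of $C$, with centre $x_i$. To each of these spheres attach $2(n+1)$ chains, one in each direction $\pm b_a$. Apart from $C$, all necks in this configuration are catenoids. By Proposition \ref{glue}, it suffices to choose the lengths of the chains so that there is an admissible zero.

Choose positive numbers $\kappa_{ia}^\pm$ such that
\begin{equation}\label{kappa}
\sum_a\beta_a\big((\kappa_{ia}^+)^2-(\kappa_{ia}^-)^2\big)b_a=v_i^0\qquad\text{for each }i.
\end{equation}
Put
\[
D_i=\sum_a(\kappa_{ia}^++\kappa_{ia}^-)D^a,\qquad D=\sum_iD_i=\sum_aK_aD^a,
\]
where $K_a=\sum_i(\kappa_{ia}^++\kappa_{ia}^-)$. Subject to \eqref{kappa}, the $K_a$ can be given arbitrary sufficiently large values. The $c$th diagonal entry of $D$ is a linear function of $(K_a)$, in which $K_c$ has coefficient $\beta_c\neq0$. So the choice can be made with $D$ invertible.

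For a large number $\ell$, give the chain with indices $(i,a,\pm)$ the length $\lfloor\kappa_{ia}^\pm\ell\rfloor$. Let $y$ be the position of $C$, and write its forces as $\ell^2\hat v_i$; dilates of a regular neck are regular. By Lemma \ref{hang}, the variables of the chains can be eliminated non-degenerately. The remaining equations are
\[
x_i=y-n_i(\hat v_i),\qquad\hat v_i=v_i^0+\ell^{-1}\big(k_i+D_ix_i+o(1)\big),\qquad\sum_i\hat v_i=0 .
\]
Here the vectors $k_i$ depend only on $\ell$ and are bounded, and the $o(1)$ terms tend to zero in $C^1$ for $x_i$ in any bounded set.

For $y$ in a fixed ball and $\ell$ large, the first two equations have a non-degenerate solution $\hat v_i(y)=v_i^0+O(1/\ell)$, by the contraction principle. Since $\sum v_i^0=0$, the last equation becomes
\[
Dy+\sum_i(k_i-D_in_i^0)+o(1)=0,
\]
again with an error which is small in $C^1$. The constant term is bounded independently of $\ell$ and of the ball. If the ball is chosen large and then $\ell$ large, this equation has a non-degenerate solution.

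At this solution, $\hat v$ is close to $v^0$ and sums to zero, so it is the force system of a regular neck near $C$. The normals at the sphere with centre $x_i$ are close to the distinct vectors $n_i^0$ and $\pm b_a$. At every other sphere there is either one normal, or two nearly opposite ones. The zero is therefore admissible.

Fix this $\ell$. Proposition \ref{glue} gives a solution for every sufficiently small $r$, that is, for every sufficiently large $\lambda$. It is diffeomorphic to the connected sum of $M$ with standard spheres, and hence to $M$. \hfill\qedsymbol

\section{Applications}

\subsection{Generic Metrics}

\begin{proof}[Proof of Main Theorem \ref{main1}]
The symmetric matrices with non-zero eigenvalues satisfying \eqref{nonres} form an open and dense set. A non-degenerate critical point persists under perturbation. So the metrics whose scalar curvature has a non-resonant critical point form an open set.

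To see that this set is dense, let $o$ be any critical point of $\Scal_g$. Let $\phi$ be a cut-off multiple of a small homogeneous quartic polynomial in normal coordinates at $o$. The scalar curvature of $e^{2\phi}g$ is $\Scal_g-2n\Delta\phi+O(|x|^4)$. The Euclidean Laplacian maps the quartic polynomials onto the quadratic ones. Thus $o$ remains critical, and its Hessian can be changed by any small symmetric matrix. Now apply Theorem \ref{general}(ii).
\end{proof}

\subsection{Round Spheres}

\begin{proof}[Proof of Main Theorem \ref{main2}]
Put $a=n+2$. Let $SU(a)\times SO(q+1)$ act on the unit sphere of $\mathfrak{su}(a)\oplus\R^{q+1}$, by conjugation on the first summand and in the standard way on the second. This sphere has dimension $a^2-1+q$. The union of the principal orbits is diffeomorphic to $X\times F_a\times\Sph^q$, where
\[
X=\Big\{(\lambda,s):\lambda_1>\dots>\lambda_a,\ \sum\lambda_i=0,\ s>0,\ |\lambda|^2+s^2=1\Big\}.
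\]
The orbit space $X$ is an open subset of a round $\Sph^{n+1}$ and carries the round metric $g$. The volume of an orbit is a constant multiple of
\[
\mathcal V=s^q\prod_{i<j}(\lambda_i-\lambda_j)^2 .
\]
The preimage of a hypersurface in $X$ has mean curvature $H+\langle\nabla\log\mathcal V,\nu\rangle$; compare \cite{HL}. This equals a constant $H_1$ exactly when the hypersurface has mean curvature $H_1\mathcal V^{-1/n}$ in the metric $\mathcal V^{2/n}g$. By Theorem \ref{general}(i), it suffices to show that $f=\log\mathcal V$ has a non-resonant critical point on $X$.

Since $\mathcal V$ vanishes on the boundary of $X$, it has an interior maximum $o$. The eigenvalues of the Hessian are found by a computation of the kind due to Calogero \cite{Ca}. Regard $f$ as a function on the cone over $X$, and let $k$ be the degree of $\mathcal V$. Then $\nabla f(o)=k\,o$, and the Hessian on the sphere is the restriction of $\Hess f-kI$ to $o^\perp$.

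The polynomials invariant under permutations of the $\lambda_i$ and under $s\mapsto-s$ are generated by $s^2$ and the power sums $\sum\lambda_i^m$ for $2\leq m\leq a$. The gradients of these generators at $o$ form a basis. If $P$ is a generator of degree $m$, then $R_P=\langle\nabla f,\nabla P\rangle$ is an invariant polynomial of degree $m-2$. Differentiating this identity at $o$ and using Euler's relation gives
\[
(\Hess f-kI)\nabla P=-km\,\nabla P+\nabla R_P .
\]
So $\Hess f-kI$ is triangular in this basis, with eigenvalues $-k$ times $2,2,3,\dots,a$. The radial direction accounts for one eigenvalue $-2k$. The Hessian on $X$ therefore has eigenvalues $-k$ times $2,3,\dots,a$. These are distinct, and for $a\leq11$ all their ratios are less than $6$. Hence $o$ is non-resonant, and the first assertion follows.

Every finitely presented group is the fundamental group of a closed stably parallelizable $4$-manifold $M$. For example, one can take the boundary of a smooth regular neighbourhood of a presentation complex embedded in $\R^5$. The manifolds $F_6$ and $\Sph^q$ with $q\geq2$ are simply connected. Taking $n=4$ and $q=N-35$ proves the second assertion.
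\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKS} N. Aronszajn, A. Krzywicki and J. Szarski, \emph{A unique continuation theorem for exterior differential forms on Riemannian manifolds}, Ark. Mat. 4 (1962).

\bibitem{Ba} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{BK} C. Breiner and N. Kapouleas, \emph{Complete constant mean curvature hypersurfaces in Euclidean space of dimension four or higher}, arXiv:1707.04008.

\bibitem{B} A. Butscher, \emph{Constant mean curvature hypersurfaces in $\Sph^{n+1}$ by gluing spherical building blocks}, arXiv:0707.2069.

\bibitem{BM} A. Butscher and R. Mazzeo, \emph{CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 11 (2012).

\bibitem{Ca} F. Calogero, \emph{Equilibrium configuration of the one-dimensional $n$-body problem with quadratic and inversely quadratic pair potentials}, Lett. Nuovo Cimento 20 (1977).

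\bibitem{CS} A. Carlotto and M. B. Schulz, \emph{Minimal hypertori in the four-dimensional round sphere}, arXiv:2109.11768.

\bibitem{ChS} A. C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.

\bibitem{FP} S. Fakhi and F. Pacard, \emph{Existence result for minimal hypersurfaces with a non-zero finite number of planar ends}, Manuscripta Math. 103 (2000).

\bibitem{FT} B. Firester and R. Tsiamis, \emph{Topology of minimal surfaces in the sphere from capillarity}, arXiv:2604.04928.

\bibitem{GL} F. Gaia and X. Li, \emph{Existence of constant mean curvature surfaces with controlled topology in 3-manifolds}, arXiv:2602.16635.

\bibitem{Hi} M. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959).

\bibitem{HL} W.-Y. Hsiang and H. B. Lawson, \emph{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. 5 (1971).

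\bibitem{K1} N. Kapouleas, \emph{Compact constant mean curvature surfaces in Euclidean three-space}, J. Differential Geom. 33 (1991).

\bibitem{K2} N. Kapouleas, \emph{Constant mean curvature surfaces constructed by fusing Wente tori}, Invent. Math. 119 (1995).

\bibitem{KMc} N. Kapouleas and P. McGrath, \emph{Generalizing the linearized doubling approach, I}, arXiv:2001.04240.

\bibitem{KZ} N. Kapouleas and J. Zou, \emph{Minimal hypersurfaces in $\Sph^4(1)$ by doubling the equatorial $\Sph^3$}, arXiv:2405.18283.

\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. 30 (1989).

\bibitem{KMP} R. Kusner, R. Mazzeo and D. Pollack, \emph{The moduli space of complete embedded constant mean curvature surfaces}, Geom. Funct. Anal. 6 (1996).

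\bibitem{La} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).

\bibitem{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 12 (1985).

\bibitem{MMP} F. Mahmoudi, R. Mazzeo and F. Pacard, \emph{Constant mean curvature hypersurfaces condensing on a submanifold}, Geom. Funct. Anal. 16 (2006).

\bibitem{MP} R. Mazzeo and F. Pacard, \emph{Constant mean curvature surfaces with Delaunay ends}, Comm. Anal. Geom. 9 (2001).

\bibitem{MR} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481, Springer, 1991.

\bibitem{PX} F. Pacard and X. Xu, \emph{Constant mean curvature spheres in Riemannian manifolds}, Manuscripta Math. 128 (2009).

\bibitem{PR} J. P\'erez and A. Ros, \emph{The space of complete minimal surfaces with finite total curvature as Lagrangian submanifold}, Trans. Amer. Math. Soc. 351 (1999).

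\bibitem{Wa} T. Wang, \emph{Embedded minimal $S^1$-bundles in $\Sph^4$}, arXiv:2606.31091.

\bibitem{We} H. Wente, \emph{Counterexample to a conjecture of H. Hopf}, Pacific J. Math. 121 (1986).

\bibitem{Y} R. Ye, \emph{Foliation by constant mean curvature spheres}, Pacific J. Math. 147 (1991).

\bibitem{ZZ} X. Zhou and J. Zhu, \emph{Min-max theory for constant mean curvature hypersurfaces}, Invent. Math. 218 (2019).

\end{thebibliography}

\end{document}
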